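\documentclass[leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lm}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{co}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\wi}{\operatorname{wi}}
\newenvironment{pf}{\noindent{\bf Proof:}}{\hfill$\Box$\par\medskip}

\begin{document}
\title{{\bf Peak sections, Lagrangian spheres, and the existence of symplectic structures on six-manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In this paper we prove that a closed simply connected 6-manifold with torsion-free homology, $b_2\geq 2$ and non-zero cubic form is always homotopy equivalent to a symplectic manifold (theorem \ref{homotopy}), and that in most cases it is itself symplectic (theorems \ref{many} and \ref{finite}).

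A closed symplectic $2n$-manifold is almost complex and has a class $a\in H^2$ with $a^n\neq0$. The question whether these conditions suffice goes back to Thurston \cite{Th}. Taubes \cite{Ta} showed that they do not in dimension 4. In higher dimensions no further obstruction is known, and even the question of which cohomology rings occur has been open (see \cite{TO}). The known constructions control only part of the topology. Gompf \cite{Go} realized all fundamental groups, and Halic \cite{Ha} realized all admissible Chern numbers by simply connected 6-manifolds. Smith, Thomas and Yau \cite{STY} used conifold transitions to exchange $b_3$ for $b_2$. Fine and Panov \cite{FP} showed that every closed oriented even-dimensional manifold receives a map of positive degree from a symplectic one. Eliashberg and Murphy \cite{EMu} keep the manifold fixed, but their symplectic form has a conical singularity.

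Let $M$ be a closed oriented simply connected smooth 6-manifold with torsion-free homology. It is automatically almost complex, so the only known obstruction is the vanishing of the cubic form $x\mapsto x^3$ on $H^2(M)$. We prove the following.
\begin{itemize}
\item If the cubic form is non-singular, $b_2(M)\geq12$ and $p_1(M)\neq0$, then $M$ is symplectic (theorem \ref{many}).
\item If the cubic form is not the product of a real linear form and a semidefinite quadratic form, then all but finitely many such manifolds with the cohomology ring of $M$ are symplectic (theorem \ref{finite}).
\item If $b_2(M)\geq2$, then $M$ is homotopy equivalent to a closed symplectic manifold if and only if its cubic form is non-zero (theorem \ref{homotopy}).
\end{itemize}
The last statement also determines the rational homotopy types of closed simply connected symplectic 6-manifolds with $b_2\geq2$ (corollary \ref{rational}). K\"ahler threefolds are much more restricted \cite{OV,ST}.

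Our starting point is Ruan's version \cite{Ru} of Donaldson's hypersurface theorem \cite{Do}. Ruan uses few peak sections, so that the hypersurface is governed by a real skeleton, and he asks for the isotropic skeleton of such a section. We go in the opposite direction. We prescribe an isotropic 2-sphere in a projective threefold $X$ with ample class $\alpha$, and use a single section that peaks along the whole sphere. Sections of this kind were used in \cite{DS,Gu,AGM} to make a hypersurface avoid an isotropic submanifold. Here they make a hypersurface $D\in|k\alpha-K_X|$ contain the sphere as a Lagrangian. Unlike vanishing cycles, these spheres are homologically essential in $X$, and their Dehn twists move the sublattice $H^2(X)\subset H^2(D)$. With the theorem of Ebeling \cite{Eb}, used as in Beauville \cite{Be}, this shows that the symplectomorphisms of $D$ realize a subgroup of finite index in the group of isometries of $H^2(D)$ fixing $\alpha$.

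We then blow up $X$ successively along spheres $C_1,\dots,C_n\subset D$ and form the symplectic sum with a second copy of $X$, twisted by a symplectomorphism of $D$. The neck of the sum has a Hamiltonian circle action with reduced space $D$, and the $C_j$ are its fixed surfaces. (For circle actions built from a prescribed path of reduced forms, compare \cite{Mc2,Ka,To}.) When the $C_j$ nearly form a basis of $H^2(D)$, almost all the homology of the pieces cancels, however complicated $X$ is. The cubic form and the Pontryagin class of the sum depend linearly on the numbers $C_i\cdot C_j$. The large symmetry group of $D$ lets us prescribe these numbers, and the classification of Wall and Jupp identifies the result.

We do not solve the existence problem completely. The method says nothing when $b_2=1$ or $p_1=0$, and it does not allow one to prescribe the first Chern class.

\medskip
\noindent{\bf Convention of notations:} Homology has integer coefficients, and Poincar\'e duality is used without comment. A \textsf{threefold} is a simply connected smooth complex projective threefold. Divisors and line bundles on it are identified with their classes. A \textsf{plane} $\langle e,f\rangle$ in a lattice is a copy of the lattice $U$ with $e^2=f^2=0$, $e\cdot f=1$. For a unimodular lattice or a closed 4-manifold, $\wi=\min(b^+,b^-)$.

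\section{Peak sections along isotropic spheres}

We will repeatedly use the following stability property. If a divisor in a K\"ahler threefold contains a Lagrangian sphere in its smooth locus, then every nearby divisor contains a nearby Lagrangian sphere. Indeed, a tubular neighborhood of the sphere in the divisor deforms into the nearby divisor. The induced forms are close and cohomologous, so Moser's argument applies.

\begin{prop}\label{peak}
Let $X$ be a threefold, $\alpha$ an ample class, and $\Theta$ an effective divisor, possibly empty. Let $\beta$ be the class of a map $S^2\to X\setminus\Theta$ with $\alpha\cdot\beta=0$. Then there are a K\"ahler form $\omega\in\alpha$, a compact set $B\subset X\setminus\Theta$ and $k_0$ such that for all $k\geq k_0$:

(1) some member of $|k\alpha|$ misses $B$;

(2) some member of $|k\alpha-K_X|$ contains in its smooth locus a Lagrangian sphere of class $\beta$, lying in the interior of $B$.
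\end{prop}
\begin{pf}
Start with a real analytic K\"ahler form in $\alpha$. The manifold of complex 2-frames in $\C^3$ is 2-connected, so the given map is covered by an isotropic monomorphism of $TS^2$. Gromov's $h$-principle for subcritical isotropic embeddings \cite[12.4]{EM} gives an isotropic sphere of class $\beta$ in $X\setminus\Theta$. Approximate it by a real analytic sphere $\Sigma$. The K\"ahler form restricts to $\Sigma$ as $d\vartheta$, with $\vartheta$ analytic and small. Since $\Sigma$ is totally real, there is a $C^2$-small function $f$, analytic near $\Sigma$, with $d^cf|_\Sigma=-\vartheta$. Adding $dd^cf$ gives a K\"ahler form $\omega$, analytic near $\Sigma$, for which $\Sigma$ is isotropic.

The complexification $\Sigma_\C$ is a smooth hypersurface in a Stein tubular neighborhood of $\Sigma$. Its normal bundle has degree $-K_X\cdot\beta$ on $\Sigma$. By the Oka principle, $\Sigma_\C$ is the zero divisor of a local holomorphic section $w$ of $-K_X$.

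Give the line bundle $\alpha$ a metric with curvature $\omega$. It has a parallel unit section over $\Sigma$, which is analytic and so extends to a local holomorphic section $\sigma$. Put $\psi=-\log|\sigma|^2$. We modify $\sigma$ so that it peaks along $\Sigma$, using a holomorphic tubular neighborhood of $\Sigma_\C$. Along $\Sigma$ the form $\partial\psi$ is analytic and vanishes on $T\Sigma_\C$. Multiplying $\sigma$ by the exponential of a fibrewise linear holomorphic function, we get $d\psi=0$ along $\Sigma$. There the Hessian of $\psi$ is a positive multiple of the K\"ahler metric plus the real part of a complex quadratic form $q$, and $T\Sigma$ lies in its kernel. Hence the Hessian is positive on $JT\Sigma$, and it does not pair $T\Sigma_\C$ with its Hermitian complement $\nu$. Multiplying $\sigma$ by the exponential of a fibrewise quadratic function, we get $q|_\nu=0$. Now $\psi$ is comparable to the square of the distance to $\Sigma$.

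Fix a small $c>0$ and a cut-off function $\chi$ that is 1 on $\{\psi\leq2c\}$ and is supported in $\{\psi<3c\}$. For large $k$ the bundle $k\alpha-2K_X$ has curvature at least $\omega$. H\"ormander's estimate \cite{Ho} gives $u_k$ with $\bar\partial u_k=\bar\partial(\chi w\sigma^k)$ and $\|u_k\|^2_{L^2}=O(e^{-2ck})$. On $\{\psi<c\}$ the quotient $u_k/\sigma^k$ is holomorphic, and the square of its $L^2$ norm is $O(e^{-ck})$. So the global holomorphic sections $s_k=\chi w\sigma^k-u_k$ satisfy $s_k/\sigma^k\to w$ smoothly on $B=\{\psi\leq c/2\}$. Since $\Sigma$ is Lagrangian in $\Sigma_\C$, the stability argument gives (2). The same construction with $1$ in place of $w$ gives (1).
\end{pf}

We will need one value of $k$ that works for infinitely many threefolds. The next proposition transplants a sphere from a fixed model to its blow-ups.

\begin{prop}\label{transplant}
Let $X',\alpha',\beta,B,k_0$ be as in proposition \ref{peak}. There is $k_1$ with the following property. Let $\pi:X\to X'$ be the blow-up of finitely many points outside $B$, with exceptional divisor $E$. Let $\alpha=s\pi^*\alpha'+\alpha''$ with $s\geq1$ an integer, and assume that

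(a) $\alpha''$ contains a semipositive $(1,1)$-form that is positive near $E$;

(b) $\alpha''-2E$ is nef and is the class of an effective divisor missing $B$.

\noindent Then for $k\geq k_1$ the classes $k\alpha$, $k\alpha-K_X$ and $k\alpha-2K_X$ are very ample. For $k\geq2k_1$, some smooth $D\in|k\alpha-K_X|$ contains a sphere $\Sigma$ of class $\beta$, Lagrangian for a K\"ahler form in $\alpha$, such that $H_2(D\setminus\Sigma)\to H_2(X)$ is onto.
\end{prop}
\begin{pf}
By (b), $\alpha''$ has a section $\tau$ that vanishes on $E$ and nowhere on $B$. Measure it in a metric whose curvature is the form $\theta$ of (a). Let $\chi$ be a convex function with $0\leq\chi'\leq1$, such that $\chi'=0$ near $-\infty$ and $\chi'=1$ near the values of $\log|\tau|^2$ on $B$. The form $\theta+dd^c\chi(\log|\tau|^2)$ is semipositive, equals $\theta$ near $E$, and vanishes near $B$. Adding $s\pi^*\omega'$, where $\omega'$ is given by proposition \ref{peak}, we get a K\"ahler form in $\alpha$ that equals $s\omega'$ near $B$.

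Choose an integer $c\geq1$ with $c\alpha'-K_{X'}$ nef. Then
\[
c\alpha-K_X=\pi^*(cs\alpha'-K_{X'})+(c-1)\alpha''+(\alpha''-2E)
\]
is nef. By \cite{De} there is a universal $m$ such that $2K_X+m\alpha+G$ is very ample for every nef $G$. So the first assertion holds with $k_1=\max(k_0,m+4c)$.

For $k\geq1$ both $k\alpha''$ and $k\alpha''-2E$ are classes of effective divisors missing $B$. Add these to the pull-backs of the divisors of proposition \ref{peak}, and perturb. For $k\geq2k_1$ we obtain transverse smooth divisors $G\in|k_1\alpha|$ and $D_1\in|(k-k_1)\alpha-K_X|$, where $G$ misses $B$ and $D_1$ contains a Lagrangian sphere of class $\beta$ in the interior of $B$. Let $D$ be close to $D_1+G$ in a general pencil through $D_1+G$, and let $\Sigma\subset D$ be the nearby Lagrangian sphere.

The total space of the pencil has nodes at the base points on the connected curve $Z=D_1\cap G$, and there is at least one such point. Take the small resolution whose central fibre is $D_1\cup\tilde G$, where $\tilde G$ is the blow-up of $G$ at these points. It shows that $D\setminus\Sigma$ contains a copy of the complement of a neighborhood of $Z$ in $\tilde G$, compatibly with the maps to $X$ up to homotopy. By the Lefschetz theorem every class in $H_2(X)$ comes from $\tilde G$. After adding a multiple of an exceptional curve, which is zero in $X$, the class has intersection number zero with $Z$. It then comes from $\tilde G\setminus Z$.
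\end{pf}

Conditions (a) and (b) can be met by placing the points suitably.

\begin{lm}\label{place}
Let $g$ be a very ample class on a threefold and $B$ a compact set missed by some $\Theta\in|g|$. Let positive integer weights $m_i$ be given in two groups. Suppose the first group has sum at most $n_0$, and the second consists of at most $n_0^3$ weights, each at most $3$. Then one can blow up distinct points outside $B$ so that, for $n>8n_0$, the class $ng-\sum m_iE_i$ is ample, and $ng-\sum(m_i+2)E_i$ is nef and is the class of an effective divisor missing $B$.
\end{lm}
\begin{pf}
Put the points of the first group on $\Theta$. Each $g-E_i$ is then nef and is represented by an effective divisor missing $B$. Next take three divisors, each a union of $n_0$ general members of $|g|$ close to $\Theta$. Their intersection is finite and has at least $n_0^3$ points, among which we choose the second group. No curve lies in all three divisors. So for any subset $I$ of the second group, $n_0g-\sum_{i\in I}E_i$ is nef, and it is represented by an effective divisor missing $B$. Both classes in the statement are sums of these classes and a positive multiple of $g$. The first stays nef when $g$ is subtracted and becomes ample when a large multiple of $g$ is added, so it is ample.
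\end{pf}

\section{Hypersurfaces with large symplectic monodromy}

We begin with three facts about lattices.

\begin{lm}\label{planes}
Let $\Lambda_0$ be a subgroup of rank $s$ in a unimodular lattice $\Lambda$, with $\Lambda_0^\perp$ even. Then $\Lambda_0^\perp$ contains $\wi(\Lambda)-2s-1$ mutually orthogonal planes.
\end{lm}
\begin{pf}
Enlarge $\Lambda_0$ to a non-degenerate primitive sublattice of rank $s'\leq2s$. Its complement has $b^\pm\geq\wi(\Lambda)-s'$, and its discriminant group has at most $s'$ generators. By \cite[1.13.5]{Ni}, an indefinite even lattice with such a discriminant group splits off a plane if its rank is at least $s'+3$. Apply this repeatedly.
\end{pf}

Let $L$ be a non-degenerate even lattice with dual $L^\vee$. For $e,z\in L$ with $e^2=e\cdot z=0$, the \textsf{transvection} $t(e,z)$ is the isometry
\[
x\mapsto x-(z\cdot x)e+(e\cdot x)z-\tfrac12z^2(e\cdot x)e.
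\]

\noindent{\bf Eichler's criterion} \cite[Proposition 3.3]{GHS}. If $L$ contains two orthogonal planes, then two primitive vectors of $L^\vee$ with the same square and the same class modulo $L$ are related by a product of transvections.

\medskip
A \textsf{vanishing lattice} is a pair $(L,\Delta)$, where $\Delta$ is a generating set of vectors of square $-2$, forming one orbit of the group $\Gamma_\Delta$ generated by their reflections, and two of which have product 1.

\medskip
\noindent{\bf Ebeling's theorem} \cite{Eb,Be}. If $(L,\Delta)$ contains the vanishing lattice of the singularity $x^3+y^3+z^4$, then $\Gamma_\Delta$ is the group of isometries of real spinor norm one that act trivially on $L^\vee/L$. In particular it contains all transvections.

\medskip
Now let $X$ be a threefold with $H^3(X)=0$, and $\alpha$ an ample class not proportional to $K_X$. Let $D\in|k\alpha-K_X|$ be smooth and very ample, with the restriction $\omega$ of a K\"ahler form in $\alpha$. Put
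\[
\Lambda=H^2(D),\qquad A=H^2(X)\subset\Lambda,\qquad L=\alpha^\perp\subset\Lambda.
\]
By the Lefschetz theorems $D$ is simply connected and $A$ is primitive and non-degenerate. Since $K_D=k\alpha$, the lattice $L$ is even. We write $x\cdot y$ for products on $D$ and $xyz$ for products on $X$. A class $C\in\Lambda$ with $C\cdot L=\Z$ is called a \textsf{root} if $\alpha\cdot C=0$ and $C^2=-2$, and a \textsf{line class} if $\alpha\cdot C=1$ and $C^2=-k-2$.

Fix $b\geq2$. We call $(X,\alpha,k)$ a \textsf{block} if the following hold.
\begin{itemize}
\item[(B1)] Every transvection of $L$, acting on $\Lambda$ by the same formula, is induced by a symplectomorphism of $(D,\omega)$.
\item[(B2)] Line classes exist. Every line class is represented by an embedded symplectic sphere, and every root by an embedded Lagrangian sphere.
\item[(B3)] There is $\eta\in A$ with $\alpha^2\eta=1$. For the form $(x,y)\mapsto\alpha xy$ on $A$, the orthogonal complement of $\alpha,\eta,K_X$ contains a subgroup $T$ on which this form is a positive multiple of $U^b$.
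\end{itemize}
The numerical invariants of a block are
\[
\rho=b_2(X),\qquad v=\alpha^3,\qquad n_+=2\alpha D^2,\qquad P=2p_1(X)\alpha-3n_+.
\]

\begin{prop}\label{blocks}
There is $\theta\in(0,1)$ such that the following holds for every large $k\equiv0$ or $1\pmod{48}$ and every $c>0$. Let $v,P$ be integers with $v$ sufficiently large,
\begin{equation}\label{window}
18k\theta<P/v+6k^2<23k\theta,
\end{equation}
and $P\equiv8v\pmod{24}$ if $k$ is even, $P\equiv2v\pmod{48}$ if $k$ is odd. Then there is a block $(X,\alpha,k)$ with invariants $v,P$ such that $n_+\geq c$ and $\wi(D)\geq5\rho+n_++c$.
\end{prop}
\begin{pf}
{\em Step 1: the family.} Let $S\subset\C\mathbb P^3$ be a smooth surface of odd degree $d$, so large that its primitive cohomology contains $U^b$ (lemma \ref{planes}). Let $Y=S\times\C\mathbb P^1$ and $h={\cal O}(1,1)$. Let $Y_0$ be the blow-up of $Y$ at one point, with ample class $\alpha_0=21h-E_0$. Apply proposition \ref{peak} to each of finitely many generators of $\alpha_0^\perp\subset H_2(Y_0)=\pi_2(Y_0)$. We get an integer $q$ such that $q\alpha_0$ is very ample and each of the resulting sets $B$ is missed by a member of $|q\alpha_0|$. Put $\epsilon=(20q)^{-3}$ and $\theta=\epsilon/(6\cdot21^3d)$. Fix an integer $R_0\geq360q$, large in terms of $\theta$.

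We consider blow-ups $X$ of $Y$ at distinct points with the following weights $m_i$:
\begin{itemize}
\item one point of weight $m_0=5^JR$, where $J\geq0$ and $R_0\leq R\leq5R_0$;
\item a chain of $J+1$ points of weights $5^J,5^{J-1},\dots,1$;
\item at most $\epsilon m_0^3$ \textsf{light} points, of weights 1, 2 or 3.
\end{itemize}
Put $\alpha=21m_0h-\sum m_iE_i$. Then $H^3(X)=0$, and $\alpha$ is not proportional to $K_X$. Condition (B3) holds with $\eta$ the exceptional divisor of the last point of the chain and $T$ in the primitive cohomology of $S$.

The number $\rho$ and all characteristic numbers of $(X,\alpha)$ are $O(m_0^3)$, while $v\geq m_0^3$. By adjunction, $D$ has Euler characteristic $k^3v+O(k^2v)$ and signature $-\frac13k^3v+O(k^2v)$. So, uniformly in the family,
\begin{equation}\label{sizes}
\wi(D)=\tfrac13k^3v+O(k^2v),\qquad n_+=2k^2v+O(kv),\qquad\rho=O(v).
\end{equation}
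This gives the two inequalities of the statement when $k$ and $v$ are large.

\smallskip
{\em Step 2: essential Lagrangian spheres.} Let $\ell_i$ be the class of a line in $E_i$, so that $\alpha\cdot\ell_i=m_i$. The group $\alpha^\perp\subset H_2(X)$ is generated by the chosen generators of $\alpha_0^\perp$ and by classes $\ell_i-t\ell_j$, where $m_i=tm_j$ and $t\in\{1,2,3,5,R\}$. Indeed, modulo these every class is a multiple of the last line of the chain. We check that proposition \ref{transplant} applies to each generator, for a suitable position of the points.

For a generator of $\alpha_0^\perp$ the model is $(Y_0,\alpha_0)$. Apply lemma \ref{place} to all points but the first, with $g=q\alpha_0$, $n=\lfloor m_0/2q\rfloor$ and $n_0=\lfloor n/9\rfloor\geq m_0/20q$, and take $s=m_0-nq$.

For $\ell_i-t\ell_j$ the model is the blow-up of $Y$ at two points, with $\alpha'=3th-tE_i-E_j$. In proposition \ref{peak} we take for $\Theta$ a member of $|h|$ missing the two points. Take $s=m_j$. Apply lemma \ref{place} on $Y$ to the remaining points, with $g=h$, $n=21m_0-3m_i\geq18m_0$ and $n_0=2m_0$. The class $\alpha''$ is the pull-back of the resulting ample class under a map that is an isomorphism near the new exceptional divisors, so (a) and (b) hold.

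Only finitely many models occur, so one $k_1$ serves the whole family. Fix the weights and $k\geq2k_1$. Consider the pairs consisting of a configuration of points with $\alpha$ and $k\alpha-2K_X$ ample and a smooth $D\in|k\alpha-K_X|$. By Kodaira vanishing they form a Zariski open set in a projective bundle over a Zariski open set in a power of $Y$. This set is connected, and K\"ahler forms in a fixed class form a convex set. By Moser's theorem all the surfaces $(D,\omega)$ are symplectomorphic, compatibly with the maps to $H_2(X)$.

Fix one of the configurations above, and let $V=A^\perp$ be the kernel of $H_2(D)\to H_2(X)$. We have found Lagrangian spheres $\Sigma_i\subset D$ which generate $L/V=\alpha^\perp\subset H_2(X)$. Moreover $\Sigma_i\cdot V=\Z$. To see this, note that $\Sigma_i^2=-2$, so $\Sigma_i$ is primitive and some class has product 1 with it. Subtract from that class one in $H_2(D\setminus\Sigma_i)$ with the same image in $H_2(X)$.

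\smallskip
{\em Step 3: conditions (B1) and (B2).} The vanishing cycles of $|D|$ generate $V$ and form one orbit of their reflection group \cite{La}. They are represented by Lagrangian spheres, and the reflection in a Lagrangian sphere is induced by its Dehn twist \cite{Se}. For $k\geq13k_1$, $D$ is a sum of 13 very ample classes, so $|D|$ generates 13-jets at a point. It therefore induces a versal deformation of a singular point $x^3+y^3+z^4$, and Ebeling's theorem applies to $V$. By Eichler's criterion every $\delta\in V$ with $\delta^2=-2$ and $\delta\cdot V=\Z$ is a vanishing cycle. The planes needed here and below exist by lemma \ref{planes} and (\ref{sizes}).

Choose $z\in V$ with $z\cdot\Sigma_i=1$, and a plane $\langle e,f\rangle$ orthogonal to $A$, $z$ and $\Sigma_i$. Then $z+e-(1+z^2/2)f$ is a vanishing cycle that has product 1 with $\Sigma_i$. Two $(-2)$-vectors with product 1 are conjugate under their reflections. So the orbit of the vanishing cycles, under the reflections in them and in the $\Sigma_i$, makes $L$ a vanishing lattice. Ebeling's theorem gives (B1), and Eichler's criterion gives (B2) for roots.

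Let $\ell,\ell'$ be lines in two different exceptional divisors of weight 1; in step 4 we will use at least one light point of each weight. In the embedding given by $k_1\alpha$, the curve $\ell\cup\ell'$ has degree $2k_1$, so it is cut out as a scheme by hypersurfaces of that degree. Hence ${\cal I}_{\ell\cup\ell'}(D)$ is globally generated for $k\geq2k_1^2+k_1$. A general section defines a smooth surface. This follows from Bertini's theorem away from the lines, and along them because a general section of a globally generated rank 2 bundle on a curve has no zero. So we may assume $\ell,\ell'\subset D$. In particular $\alpha$ is primitive in $\Lambda$, and $L^\vee=\Lambda/\Z\alpha$.

By adjunction $\ell^2=-k-2$. If a prime $p$ divided $\ell\cdot L$, then $\ell\equiv j\alpha\pmod{p\Lambda}$ for some $j$. Pairing with $\ell'$ gives $p\mid j$, which contradicts $\alpha\cdot\ell=1$. So $\ell$ is a line class. Any two line classes define primitive vectors of $L^\vee$ with the same square and the same class modulo $L$. Eichler's criterion and (B1) complete the proof of (B2).

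\smallskip
{\em Step 4: the values of $v$ and $P$.} Put
\[
Q=P+6k^2v=12kK_X\alpha^2+2(p_1(X)-3K_X^2)\alpha.
\]
For $Y$ with the class $\lambda h$, where $\lambda=21m_0$, we have
\[
(v,Q)=(3d\lambda^3,\ 24kd(d-5)\lambda^2-24d'\lambda),
\]
where $d'=d(d^2-9d+23)/3$ is an odd integer. A point of weight $m$ adds the vector $u_m=(-m^3,\,24km^2+16m)$. We have
\[
u_2-8u_1=(0,-96(k+1)),\qquad u_3-27u_1=(0,-48(9k+8)).
\]
Let $\partial$ be the residue of $Q+(24k+16)v$ modulo 48 if $k$ is odd, and modulo 96 if $k$ is even. All $u_m$ lie in the lattice $\partial=0$, and $u_1,u_2,u_3$ generate it.

If $k$ is odd, then $\partial=0$ both for $Y$ and for the prescribed pair $(v,Q)$. If $k$ is even, then $\partial$ is a multiple of 24 for the prescribed pair, and $\partial=24(2-d')\lambda$ for $Y$. Since $\lambda\equiv R\pmod4$, we can fix $R$ modulo 4 so that the two residues agree.

Let $(v_0,Q_0)$ be the invariants without light points. Then
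\[
v_0=m_0^3\,(3\cdot21^3d-1+O(R_0^{-3})),\qquad Q_0=O(km_0^2).
\]
Successive admissible values of $m_0$ have ratio $1+O(1/R_0)$. So for large $v$ we can choose $m_0$ with $\theta v\leq v_0-v\leq2\theta v$. By (\ref{window}), the slope $(Q-Q_0)/(v_0-v)$ lies between $9k-o(1)$ and $23k+o(1)$ as $v\to\infty$. The corresponding slopes of $u_3$ and $u_1$ are $8k+16/9$ and $24k+16$. Thus $(v-v_0,Q-Q_0)$ is a vector of the lattice $\partial=0$, far inside the cone spanned by $u_1$ and $u_3$. It is therefore a combination of $u_1,u_2,u_3$ with positive integer coefficients. We take these as the numbers of light points. Their sum is at most $2\theta v\leq\epsilon m_0^3$, as required.
\end{pf}

\section{Twisted symplectic sums}

From now on a \textsf{6-manifold} is closed, oriented, smooth and simply connected, with torsion-free homology. Its invariants are $H=H^2$, the trilinear form $\mu$ on $H$, the class $w=w_2\in H/2H$, the linear form $p=p_1\in H^*$, and $r=b_3/2$. We write $\mu(x)$ for $\mu(x,x,x)$. By Wall \cite{Wa} and Jupp \cite{Ju}, these invariants determine the manifold up to diffeomorphism, and a system $(H,\mu,w,p,r)$ occurs if and only if
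\begin{equation}\label{jupp}
\mu(W)\equiv p(W)\pmod{48}\quad\mbox{for every $W\in H$ reducing to $w$.}
\end{equation}
The homotopy type depends on $p$ only modulo 48 (\cite{Zh}, see also \cite[\S1]{OV}).

\medskip
\noindent{\bf \S\,4.1 The construction:} Fix a block $(X,\alpha,k)$ and a free abelian group $H=\Z a\oplus F$ of rank $b$. We regard elements of $F^*$ as linear forms on $H$ that vanish on $a$. Consider the following data:
\begin{itemize}
\item linear maps $\iota_1,\iota_2:H\to A$ with $\iota_1(a)=\iota_2(a)=\alpha$;
\item a product $\gamma$ of transvections of $L$, acting on $\Lambda$;
\item classes $C_1,\dots,C_n\in\Lambda$, each a root or a line class;
\item forms $\lambda_1,\dots,\lambda_n\in F^*$ and a vector $y\in F\otimes\R$.
\end{itemize}
Put $\hat H=H\oplus\Z u$. Extend the maps by $\iota_1(u)=D$ and $\iota_2(u)=-D$, and each $\lambda_j$ by $\lambda_j(u)=1$. Define
\[
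\phi_j=\iota_1-\sum_{i\leq j}\lambda_iC_i:\hat H\to\Lambda,\qquad t_j=-\lambda_j(y).
\]
We call the data \textsf{admissible} if:
\begin{itemize}
\item[(A1)] $\phi_n=\gamma\iota_2$.
\item[(A2)] $t_1<\dots<t_n$, and $\phi_{j-1}(y+t_ju)\cdot C_j>0$ whenever $C_j$ is a root.
\item[(A3)] The $\lambda_j$ generate $(\hat H/\Z a)^*$, and $A+\gamma A+\sum\Z C_j$ is a primitive subgroup of $\Lambda$ of rank $2\rho+n-b-1$.
\end{itemize}

\begin{prop}\label{sum}
Admissible data give a symplectic 6-manifold $M'$ with $H^2(M')=H$ and $c_1(M')=-ka$, for which $b_3/2$ is the corank of the subgroup in (A3). With $m_j=\lambda_j(x)$ and $\nu_j=C_j^2+\phi_{j-1}(u)\cdot C_j$, its cubic form and Pontryagin class are
\begin{equation}\label{inv}
\begin{aligned}
\mu'(x)&=(\iota_1x)^3+(\iota_2x)^3-\sum_j\left(3m_j^2\,\phi_{j-1}(x)\cdot C_j-m_j^3\nu_j\right),\\
p'(x)&=p_1(X)(\iota_1x+\iota_2x)-\sum_j\left(3\phi_{j-1}(x)\cdot C_j-m_j\nu_j\right).
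\end{aligned}
\end{equation}
\end{prop}
\begin{pf}
We use two operations on a closed symplectic manifold $(Z,\Omega)$ that contains $D$ as a symplectic hypersurface with normal class $N$.

{\em Stretching.} Suppose that $\omega_t=\Omega|_D+t\sigma$ is symplectic for $0\leq t\leq T$, where $\sigma$ is a closed form in the class $N$. Complete $Z\setminus D$ to a manifold bounded by the circle bundle of $N$. Attach the product of this bundle with $[0,T]$, with the form $\omega_t+dt\wedge\vartheta$, where $\vartheta$ is a connection form with $d\vartheta=\sigma$. Then collapse the circles at $t=T$ \cite{Le}. We obtain a deformation of $\Omega$ whose restriction to $D$ is $\omega_T$.

{\em Blowing up} \cite{Mc1}. Let $C\subset D$ be a symplectic sphere. Near $C$, identify $(Z,D)$ with a sum of two Hermitian line bundles and its first summand, carrying a coupling form. Blow up fibrewise. On the blown-up fibre use the pull-back of the standard form plus $\varepsilon$ times a fixed invariant closed $(1,1)$-form, supported near the exceptional curve and of area one on it. For small $\varepsilon>0$ the coupling construction gives a symplectic form on the blow-up. The proper transform is identified with $D$ and has normal class $N-C$. The form restricts to it as $\Omega|_D-\varepsilon\sigma_C$, where $\sigma_C$ is dual to $C$ and independent of $\varepsilon$.

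Represent the $C_j$ by spheres as in (B2); they need not be disjoint. Take two copies of $X$. By (B1), we may identify the hypersurface in the second copy with $(D,\omega)$ so that the restriction map is $\gamma:A\to\Lambda$. Choose $t_0<t_1$ and $t_{n+1}>t_n$, and put $\xi(t)=\phi_j(y+tu)$ on $[t_j,t_{j+1}]$. This path is continuous, because $\lambda_j(y+t_ju)=0$, and its slope on this interval is $\phi_j(u)$. Choose closed forms $\zeta_j\in\xi(t_j)$. By (A2) we may take $\zeta_j$ positive on $C_j$ when $C_j$ is a root. We take $\zeta_0$ to be the restriction of a closed form on the first copy of $X$. By (A1) we may take $\zeta_{n+1}$ to be the restriction of a closed form on the second copy.

For small $\delta>0$, the forms $\omega_j=\omega+\delta\zeta_j$ lie in a convex neighborhood of $\omega$ consisting of symplectic forms, and $C_j$ is symplectic for $\omega_j$. Also $\omega_0$ and $\omega_{n+1}$ extend to symplectic forms on the two copies of $X$, close to the K\"ahler form.

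Start with the first copy and stretch from $\omega_0$ to $\omega_1$. Blow up $C_1$ with a small $\varepsilon<\delta(t_2-t_1)$. The class of $\omega_2$ differs from that of the new form on $D$ by a positive multiple of the new normal class $\phi_1(u)$, so we can stretch to $\omega_2$. Continuing, we obtain an $n$-fold blow-up $X_n$ in which $D$ has the form $\omega_{n+1}$ and the normal class $\phi_n(u)=-\gamma D$. Let $M'$ be the symplectic sum \cite{Go,MW} of $X_n$ and the second copy of $X$ along $D$.

The fundamental groups of $X_n\setminus D$ and $X\setminus D$ are normally generated by a meridian of $D$. This meridian bounds a disc in a fibre of the last exceptional divisor. Hence $M'$ is simply connected.

Let $M_0=X_n\cup_DX$. We have $H^2(X_n)=A\oplus\bigoplus\Z E_j$, with $E_j|_D=C_j$, and $H^3(X_n)=0$. So $H^2(M_0)$ and $H^3(M_0)$ are the kernel and cokernel of the difference of restrictions $H^2(X_n)\oplus A\to\Lambda$. By (A3) the cokernel is free, say of rank $r$, and the kernel has rank $b+1$. By (A1), the map
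\[
x\mapsto\Big(\iota_1x-\sum\lambda_j(x)E_j,\ \iota_2x\Big)
\]
sends $\hat H$ to the kernel. It is split injective, by (A3) and because $\alpha$ is primitive. Thus $H^2(M_0)=\hat H$.

The collapsing map $M'\to M_0$ is a circle bundle over $D$ and a homeomorphism elsewhere. Since $H^1(D)=0$, its Leray sequence gives exact sequences
\[
H^0(D)\to\hat H\to H^2(M')\to0,\qquad0\to H^3(M_0)\to H^3(M')\to\Lambda.
\]
The primitive class $u$ dies in $M'$, because the trivializations of ${\cal O}(D)$ and ${\cal O}(-D)$ off $D$ on the two sides match along the circle bundle. So $H^2(M')=\hat H/\Z u=H$. The group $H^3(M')$ is free, so all homology of $M'$ is torsion-free. Its Euler characteristic is $2(2\rho+n-b_2(D))=2(b+1-r)$, whence $b_3(M')=2r$.

Finally, $TM'$ is pulled back from the bundle on $M_0$ glued from the logarithmic tangent bundles of the two sides. On each side this bundle has first Chern class $-(K+D)=-k\alpha$ and Pontryagin class $p_1-D^2$. The two terms $D^2$ cancel on classes of $M_0$, since the normal classes are opposite. So $\mu'$ and $p'$ are the sums of the corresponding numbers of $X_n$ and $X$. For the blow-up of a sphere $C$ with normal degree $\nu$, replacing $x$ by $x-mE$ changes $x^3$ by $-3m^2x\cdot C+m^3\nu$ and $p_1x$ by $-3x\cdot C+m\nu$. This gives (\ref{inv}).
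\end{pf}

\noindent{\bf \S\,4.2 Prescribing the invariants:} We first describe the possible differences between two systems of invariants.

\begin{lm}\label{flops}
Let ${\cal G}$ be the group of pairs $(\mu,p)$ of a symmetric trilinear and a linear integral form on $F$ with $4\mu(x)\equiv p(x)\pmod{24}$ for all $x$. Then ${\cal G}$ is generated by finitely many pairs $(\beta^3,4\beta)$ with $\beta\in F^*$.
\end{lm}
\begin{pf}
Let $\varepsilon_i$ be a basis of $F^*$. The congruence shows that $\mu(x)$ is additive modulo 2, that is, $\mu_{iij}\equiv\mu_{ijj}\pmod2$. So we can make $\mu=0$ by subtracting multiples of the pairs with $\beta=\varepsilon_i+\varepsilon_j+\varepsilon_l$, then $\beta=\varepsilon_i\pm\varepsilon_j$, then $\beta=\varepsilon_i$. What remains has the form $(0,24\beta)=8(\beta^3,4\beta)-((2\beta)^3,8\beta)$. Finitely many pairs suffice since ${\cal G}$ is finitely generated.
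\end{pf}

\begin{prop}\label{realize}
There is a constant $c_b$ with the following property. Let $M$ be a 6-manifold with invariants $(H,\mu,w,p,r)$, where $H$ has rank $b\geq2$, and let $a\in H$ be primitive. Suppose there is a block such that $ka$ reduces to $w$ and
\[
2v=\mu(a),\qquad P=p(a),\qquad n_+\geq c_b,\qquad\wi(D)\geq5\rho+n_++c_b+r.
\]
Then $M$ has a symplectic form with $c_1=-ka$.
\end{prop}
\begin{pf}
Write $H=\Z a\oplus F$. Choose a basis $\varepsilon_1,\dots,\varepsilon_{b-1}$ of $F^*$ and put $\varepsilon_0=0$. Choose $y$ so that $\lambda\mapsto\lambda(y)$ is injective on $F^*$. Let ${\cal B}\subset F^*$ be a finite set as in lemma \ref{flops}, with signs chosen so that $\beta(y)>0$ for $\beta\in{\cal B}$. Let $\Pi_0\subset F^*$ consist of the forms
\[
\varepsilon_i+s\varepsilon_1\quad(0\leq i<b,\ |s|\leq2),\qquad-s\beta\quad(\beta\in{\cal B},\ 0\leq s\leq5),
\]
with $s$ an integer. The sizes of ${\cal B}$ and $\Pi_0$ are bounded in terms of $b$.

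We will construct admissible data in which all roots precede all line classes. The line classes will be written $C_\lambda$, where their forms $\lambda$ run through a set $\Pi\supset\Pi_0$ of $n_+$ distinct elements, in order of increasing $-\lambda(y)$.

\smallskip
{\em Step 1: the maps $\iota_1,\iota_2$ and the set $\Pi$.} For $x\in F$ put
\[
m(x)=\mu(a,a,x),\qquad\iota_1x=m(x)\eta+\tau(x),\qquad\iota_2x=0,
\]
where $\eta$ and $T$ are as in (B3) and $\tau:F\to T$ is linear. We choose $\tau$ and $\Pi$ so that for $x,x'\in F$
\begin{equation}\label{moments}
\begin{aligned}
\sum_{\lambda\in\Pi}\lambda(x)&=(\alpha D\eta)\,m(x),\\
\sum_{\lambda\in\Pi}\lambda(x)\lambda(x')&=(\alpha\eta^2)\,m(x)m(x')-\mu(a,x,x')+\alpha\,\tau(x)\tau(x').
\end{aligned}
\end{equation}
Let the form on $T$ be $\kappa$ times $U^b$. The last term can then be any symmetric form divisible by $2\kappa$. So it suffices to solve the second equation modulo $2\kappa$, without that term.

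Wu's formula $x^2x'+xx'^2\equiv w_2xx'\pmod2$ gives $\mu(a,x,x)\equiv(k+1)m(x)$ on $M$ and $\alpha D\eta\equiv k+1+\alpha\eta^2$ on $X$. So for $x'=x$ the two right-hand sides agree modulo 2. Start with $\Pi_0$ and add one element to satisfy the first equation. The error in the second is then a symmetric matrix with even diagonal. Remove each off-diagonal entry $j$ with a triple $j\varepsilon_i,\ \varepsilon_l,\ -j\varepsilon_i-\varepsilon_l$; the diagonal stays even. Remove each diagonal entry modulo $2\kappa$ with four pairs $\pm j\varepsilon_i$, by the four squares theorem. The number of elements used is bounded in terms of $b$, and we add zeros until there are $n_+$. Finally, add elements of $2\kappa F^*$ with sum zero to the new elements, so that all elements become distinct.

\smallskip
{\em Step 2: the isometry $\gamma$ and most line classes.} Let $\alpha,x_2,\dots,x_\rho$ be a basis of $A$. Since $A$ is primitive, there are $x_i^*\in L$ with $x_i^*\cdot x_j=\delta_{ij}$. Let $\ell$ be a line class. By lemma \ref{planes} there are
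\[
(\rho-1)+(n_+-b)+c_b+(r+b)
\]
mutually orthogonal planes orthogonal to $A$, to $\ell$ and to the $x_i^*$.

Using the first $\rho-1$ planes $\langle e_i,f_i\rangle$, put $\gamma=\prod t(e_i,-x_i^*)$, so that $\gamma x_i=x_i+e_i$. Assign the next $n_+-b$ planes $\langle e_\lambda,f_\lambda\rangle$ to the elements $\lambda\in\Pi$ other than $\varepsilon_0,\dots,\varepsilon_{b-1}$, and put $C_\lambda=\ell+e_\lambda$. This is a line class, since $C_\lambda\cdot f_\lambda=1$. Pairing with the $f_i$ and $f_\lambda$ shows that
\[
\Lambda_0=A+\gamma A+\sum\Z C_\lambda
\]
is primitive, of rank $2\rho-1+n_+-b$. Let $\Lambda_1$ be the sum of the next $c_b$ planes. Then $\Lambda_0\subset\Lambda_1^\perp$, and the unused planes show that $\Lambda_1^\perp/\Lambda_0$ has rank greater than $r$.

\smallskip
{\em Step 3: the roots.} Choose $z_1,\dots,z_s\in\Lambda_1^\perp$ that map to all but $r$ elements of a basis of $\Lambda_1^\perp/\Lambda_0$. Since $\Lambda_0$ contains a line class, we may take $z_i\in L$. Since $A$ is non-degenerate and $D$ is not proportional to $\alpha$, we may add an element of $A\cap L$ to $z_1$ so that $D\cdot z_1\neq0$.

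Let $\langle e,f\rangle$ and $\langle e',f'\rangle$ be two of the planes in $\Lambda_1$. For $z\in L$ orthogonal to $e$ and $f$, the class $\hat z=z+e-(1+z^2/2)f$ is a root. Let $z$ run through $0$, $e'-f'$, the $z_i$, and the standard generators of the planes of $\Lambda_1$ other than $\langle e,f\rangle$. The resulting roots form a basis of $\Lambda_1\oplus\bigoplus\Z z_i$.

Their intersection graph is connected. Indeed $\hat z\cdot\hat0=-2-z^2/2$, and if $z_i^2=-4$ then $\hat z_i$ has product 1 with the root $e'-f'+e$. Number the roots $C_1,\dots,C_{n_0}$ so that $C_1=\hat z_1$ and each later root has non-zero product with an earlier one. For any choice of signs of these roots, each number
\[
\phi_{j-1}(y+t_ju)\cdot C_j=\Big(\iota_1y+t_jD-\sum_{i<j}(t_j-t_i)C_i\Big)\cdot C_j
\]
is a non-constant affine function of $t_1,\dots,t_j$. The possible values of $t_j$ form an infinite subgroup of $\R$, because $b\geq2$. So we can choose $\lambda_1,\dots,\lambda_{n_0}$ such that none of these finitely many functions vanishes and $t_1<\dots<t_{n_0}<-\lambda(y)$ for all $\lambda\in\Pi$. Choosing the signs of $C_1,C_2,\dots$ in turn, we obtain (A2).

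\smallskip
{\em Step 4: the remaining line classes.} The extensions of $\varepsilon_0,\dots,\varepsilon_{b-1}$ form a basis of $(\hat H/\Z a)^*$, and $\iota_1-\gamma\iota_2$ vanishes on $a$. So (A1) determines the classes $C_{\varepsilon_i}$ uniquely. They lie in $\Lambda_0\oplus\Lambda_1\oplus\bigoplus\Z z_i$. Hence (A3) holds, with corank $r$.

By the first equation of (\ref{moments}) and the definition of $n_+$, we have $\alpha\cdot(\iota_1-\gamma\iota_2)=\sum_{\lambda\in\Pi}\lambda$ on $\hat H$. Pairing (A1) with $\alpha$ therefore gives $\alpha\cdot C_{\varepsilon_i}=1$. Since $K_D=k\alpha$, it follows that $C_{\varepsilon_i}^2\equiv k\pmod2$. We still have to turn these classes into line classes.

If $c_b$ is large enough, lemma \ref{planes} gives $b+|{\cal B}|$ mutually orthogonal planes in $\Lambda_1$ that are orthogonal to $\phi_{n_0}(\hat H)$ and to the $C_{\varepsilon_i}$, hence to all $C_\lambda$. Call $g:\Pi\to\Z$ a \textsf{relation} if $\sum g(\lambda)=0$ and $\sum g(\lambda)\lambda=0$ in $F^*$. Given relations $g,g'$ and one of these planes $\langle e,f\rangle$ that has not yet been used, we can make the substitution
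\begin{equation}\label{move}
C_\lambda\ \longmapsto\ C_\lambda+g(\lambda)e+g'(\lambda)f\qquad(\lambda\in\Pi).
\end{equation}
It preserves (A1) and (A2). It preserves (A3), because $\Lambda_1$ lies in the span of the roots. It changes $C_\lambda\cdot C_{\lambda'}$ by $g(\lambda)g'(\lambda')+g(\lambda')g'(\lambda)$, and does not change the products of the $C_\lambda$ with $\phi_{n_0}(\hat H)$.

For each $i$, let $g$ take the values $1,-2,1$ at $\varepsilon_i,\ \varepsilon_i+\varepsilon_1,\ \varepsilon_i+2\varepsilon_1$, and let $g'$ take the values $c,-2c,c$ at $\varepsilon_i,\ \varepsilon_i-\varepsilon_1,\ \varepsilon_i-2\varepsilon_1$, with all other values zero. Then (\ref{move}) changes $C_{\varepsilon_i}^2$ by $2c$, changes no other square, and makes $C_{\varepsilon_i}\cdot f=1$. With suitable integers $c$, all $C_\lambda$ become line classes. The data are now admissible.

\smallskip
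{\em Step 5: the cubic form and the Pontryagin class.} Let $M'$ be given by proposition \ref{sum}. It has the same $H$, $w$ and $r$ as $M$. By (\ref{inv}), $p'(a)=P=p(a)$ and
\[
\mu'(a,x,x')=\alpha(\iota_1x)(\iota_1x')+\alpha(\iota_2x)(\iota_2x')-\sum_{\lambda\in\Pi}\lambda(x)\lambda(x').
\]
This equals $\mu(a,x,x')$ for all $x,x'\in H$, by $2v=\mu(a)$, by $\alpha^2\eta=1$, and by (\ref{moments}). So $(\mu-\mu',p-p')$ is a pair of forms on $H/\Z a=F$. Applying (\ref{jupp}) to $M$ and $M'$ with $W=ka+2x$, we see that this pair lies in ${\cal G}$.

By lemma \ref{flops} it remains to add an arbitrary multiple $c(\beta^3,4\beta)$ to $(\mu',p')$ for each $\beta\in{\cal B}$. Apply (\ref{move}) with the relations supported on the forms $-s\beta$, $s=0,\dots,5$, with values
\[
g=(2,-3,0,1,0,0),\qquad g'=c\,(0,0,1,0,-3,2).
\]
Their supports are disjoint, so the $C_\lambda$ remain line classes. These six classes occur in order of increasing $s$, because $\beta(y)>0$. For $i<j$, the product $C_i\cdot C_j$ enters (\ref{inv}) with coefficient $3m_im_j^2-m_j^3$ in $\mu'$ and $3m_i-m_j$ in $p'$. Put $G_{st}=g_sg'_t+g_tg'_s$. The changes of $\mu'$ and $p'$ are
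\[
\sum_{s<t}(t^3-3st^2)\,G_{st}\,\beta^3=c\beta^3,\qquad\sum_{s<t}(t-3s)\,G_{st}\,\beta=4c\beta.
\]
So we can achieve $(\mu',p')=(\mu,p)$. By the theorem of Wall and Jupp there is then a diffeomorphism between $M'$ and $M$ inducing the identity of $H$.
\end{pf}

\noindent{\bf Remark:} The class $y$ only serves to put the spheres $C_j$ at different levels of the neck. If $b=1$ all levels coincide, and the spheres would have to be disjoint. This is why the case $b_2=1$ is excluded.

\section{The existence theorems}

\noindent{\bf \S\,5.1 A numerical criterion:} Let $M$ be a 6-manifold with $b_2\geq2$. Call $a\in H$ \textsf{suitable} if it is primitive, $\mu(a)$ is even, and $a$ reduces to $w$ in case $w\neq0$.

There is a non-zero class $w_0\in H/2H$ all of whose primitive lifts are suitable. If $w\neq0$ take $w_0=w$, since $wx^2=Sq^2(x^2)=0$ for all $x$. If $w=0$, then $\mu(x)$ is additive modulo 2 by Wu's formula, so it vanishes on some $w_0\neq0$.

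\begin{theorem}\label{criterion}
For $b\geq2$ and $r\geq0$ there are non-empty bounded open intervals $I_0,I_1$ of negative numbers and a number $v_*$ with the following property. Let $M$ be a closed oriented simply connected 6-manifold with torsion-free homology, $b_2=b$ and $b_3=2r$. Put $I=I_0$ if $M$ is spin and $I=I_1$ otherwise. If there is a suitable class $a$ with
\[
a^3\geq v_*,\qquad p_1(M)\,a/a^3\in I,
\]
then $M$ is symplectic.
\end{theorem}
\begin{pf}
Fix $k$ as in proposition \ref{blocks}, with $k\equiv0\pmod{48}$ in the spin case and $k\equiv1\pmod{48}$ otherwise. Then $ka$ reduces to $w$. Take $I=(-3k^2+9k\theta,\,-3k^2+11k\theta)$. The integers $v=\mu(a)/2$ and $P=p(a)$ satisfy (\ref{window}). They satisfy the congruence of proposition \ref{blocks} by (\ref{jupp}), with $W=2a$ in the spin case and $W=a$ otherwise. Apply that proposition with $c=c_b+r$, and then proposition \ref{realize}.
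\end{pf}

\noindent{\bf \S\,5.2 Cubic forms in many variables:} The criterion is a Diophantine condition, which can be verified by the circle method. We use the following theorems. Let $f$ be an integral cubic polynomial in $n$ variables that has a zero modulo every prime power, and let $f_0$ be its cubic part. Then $f$ has an integer zero in each of two cases:
\begin{itemize}
\item the singular locus of the projective hypersurface $f_0=0$ has dimension less than $n-10$, the empty set having dimension $-1$ (Browning and Heath-Brown \cite{BH});
\item $f_0$ vanishes on no rational subspace of codimension less than 17 (Davenport and Lewis \cite{DL}).
\end{itemize}

\begin{theorem}\label{many}
Let $M$ be a closed simply connected 6-manifold with torsion-free homology and $p_1(M)\neq0$. Suppose that its cubic form is non-singular over $\C$ and $b_2(M)\geq12$, or that its cubic form vanishes on no rational subspace of codimension less than $18$. Then $M$ is symplectic.
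\end{theorem}
\begin{pf}
Let $\mu_0$ be the restriction of $\mu$ to $\ker p$. A hyperplane section of a non-singular cubic has only finitely many singular points. So $\mu_0$ satisfies one of the two hypotheses above. It is also absolutely irreducible. Otherwise it would have a linear factor over a field of degree at most 3. It would then vanish on a rational subspace of codimension at most 3, and its singular locus would have codimension at most 2 in projective space.

Choose a primitive lift $a_0$ of $w_0$ such that $p(a_0)<0$ and $\mu(a_0,a_0,\cdot)$ is non-zero on $\ker p$. For all large primes $q$, the form $\mu_0$ is absolutely irreducible modulo $q$, and so is every polynomial whose cubic part is a non-zero multiple of it. By the Lang--Weil estimate \cite{LW}, for $q$ beyond a bound depending only on $\mu_0$, all these polynomials have a non-singular zero modulo $q$. Let $N>0$ be an even integer divisible by $p(a_0)$ and by all primes up to this bound.

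Fix a large $j$, and let $l\equiv1\pmod{N^j}$ be a large prime. The numbers $n$ with $l\,p(a_0)/n\in I$ form an interval of positive numbers whose length is proportional to $l$. So we can choose such an integer $n\geq v_*$ with $n\equiv\mu(a_0)\pmod{N^j}$ and $l\nmid n$. Consider
\[
f(x)=\mu(la_0+Nx)-n,\qquad x\in\ker p.
\]
For $q\nmid N$ it has a $q$-adic zero, by the choice of $N$ and Hensel's lemma. For $q\mid N$ we have $f(0)\equiv0\pmod{N^j}$, while the gradient of $f$ at $0$ has finite $q$-adic valuation independent of $j$ and $l$. So Hensel's lemma applies again if $j$ is large. Therefore $f$ has an integer zero $x$.

The class $a=la_0+Nx$ lifts $w_0$, and it has $\mu(a)=n$ and $p(a)=l\,p(a_0)$. A prime dividing $a$ would divide both numbers, hence $N$, hence $a_0$. So $a$ is primitive, and theorem \ref{criterion} applies.
\end{pf}

\noindent{\bf \S\,5.3 Arbitrary cubic forms:} Let ${\cal P}\subset H^*\otimes\R$ be the open cone of linear forms $p$ such that $\mu(x)>0>p(x)$ for some real $x$. It is non-empty if $\mu\neq0$. If $p\neq0$ is not in ${\cal P}$, then $p(x)\mu(x)\geq0$ for all $x$. In that case $\mu$ vanishes on $\ker p$, and $\mu$ is the product of $p$ and a semidefinite quadratic form.

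\begin{theorem}\label{finite}
Fix $H$ of rank at least $2$, $\mu$ and $r$, and a closed cone ${\cal C}\subset{\cal P}\cup\{0\}$. All but finitely many closed simply connected 6-manifolds with torsion-free homology, invariants $H,\mu,r$, and $p_1\in{\cal C}$ are symplectic. In particular, if $\mu$ is not the product of a real linear form and a semidefinite quadratic form, then all but finitely many such manifolds with this cohomology ring are symplectic.
\end{theorem}
\begin{pf}
Let $p_0\in{\cal C}$ have norm one, and choose $x$ with $\mu(x)>0>p_0(x)$. After rescaling $x$ we have $p_0(x)/\mu(x)\in I$. There are neighborhoods $O$ of $x$ and $O'$ of $p_0$ on which this still holds, with $\mu$ bounded below on $O$ by a positive constant.

Since the rank is at least 2, M\"obius inversion shows that the primitive lifts of $w_0$ have positive density in large dilates of any ball. So $tO$ contains a suitable class $a$ for all large $t$. If $p\in t^2O'$, then $p(a)/\mu(a)\in I$ and $\mu(a)\geq v_*$, and theorem \ref{criterion} applies. By compactness of the unit sphere of ${\cal C}$, it applies to all $p\in{\cal C}$ outside a bounded set. Only finitely many pairs $(w,p)$ remain, hence only finitely many manifolds. Under the last hypothesis we can take ${\cal C}=H^*\otimes\R$.
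\end{pf}

\begin{theorem}\label{homotopy}
A closed simply connected 6-manifold $M$ with torsion-free homology and $b_2(M)\geq2$ is homotopy equivalent to a closed symplectic manifold if and only if $x^3\neq0$ for some $x\in H^2(M)$.
\end{theorem}
\begin{pf}
The condition is necessary. If it holds, choose an integral form $p_0\in{\cal P}$. Replacing $p$ by $p+48jp_0$ preserves (\ref{jupp}), and gives manifolds $M_j$ homotopy equivalent to $M$. For large $j$ their Pontryagin classes lie in a closed subcone of ${\cal P}\cup\{0\}$ and tend to infinity. So $M_j$ is symplectic for large $j$, by theorem \ref{finite}.
\end{pf}

\begin{co}\label{rational}
Let ${\cal H}$ be a rational Poincar\'e duality algebra of formal dimension $6$, with ${\cal H}^1=0$, $\dim{\cal H}^2\geq2$, and $x^3\neq0$ for some $x\in{\cal H}^2$. Then ${\cal H}$ is the rational cohomology ring of a closed simply connected symplectic manifold.
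\end{co}
\begin{pf}
The algebra is determined by its cubic form and the even number $\dim{\cal H}^3$. Choose a lattice $H\subset{\cal H}^2$ on which the trilinear form is divisible by 6. Then (\ref{jupp}) holds with $w=0$ and $p=0$, and we apply theorem \ref{homotopy}.
\end{pf}

\noindent{\bf Remark:} Closed simply connected 6-manifolds are formal \cite{NM}. So every such manifold with $b_2\geq2$ and non-zero rational cubic form, with or without torsion, has the rational homotopy type of a closed symplectic manifold.

\medskip
\noindent{\bf Remark:} The exceptions in theorems \ref{many} and \ref{finite} arise because all our blocks have $P<0$. We know no reason why the exceptional manifolds should fail to be symplectic.

\end{document}
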